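# Intersections of algebraic function fields: uniform bounds and decidability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a function field of genus $g$ over a field $K$ of characteristic zero, and let $F_1,F_2$ be subfields of indices $d_1,d_2$. We show that if $F_1\cap F_2\neq K$, then its index is bounded by a polynomial in $g,d_1,d_2$, apart from one step whose Galois closure has genus at most one. Over finitely generated fields that step is bounded too. Over $\mathbb Q$, the whole index is at most $10^{15}(g+d_1+d_2)^{19}$. This gives an algorithm for computing intersections of function fields of one variable. In particular, it is decidable whether two rational functions have a common composite. The proof applies isoperimetry to the Galois action on the orbit graph of a correspondence.

## 1. Introduction

### 1.1 The problem and previous results

The *intersection problem* asks whether two subfields $F_1,F_2$ of a function field of one variable share a nonconstant element. It contains the following two questions.

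* **Common composites.** Given rational functions $f_1,f_2$, are there nonconstant rational functions $A_1,A_2$ with $A_1\circ f_1=A_2\circ f_2$?
* **Separation of variables.** Does a given irreducible polynomial $p(x,y)$ divide the numerator of $A_1(x)-A_2(y)$ for some nonconstant rational functions $A_1,A_2$?

The polynomial versions are solved in characteristic zero, by Ritt [Ri], Binder [Bi], and Buchacher, Kauers and Pogudin [BKP]. The rational problem, whose difficulty was pointed out by Zieve [Zi], has remained open. The best previous results are these.

* Fried [Fr] proved that the intersection is nontrivial exactly when a certain generic orbit is finite. Krishnamoorthy [Kr] and Bellaïche [Be] gave further criteria of this kind.
* Bostan, Bousquet-Mélou and Melczer [BBM], Bonnet and Hardouin [BH], and Buchacher [Bu] gave semi-algorithms, which need not stop when the intersection is trivial. Turning such a procedure into an algorithm is posed as an open question in [Bu].
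* Pakovich [P2] characterized the intersections of least possible index when one of the extensions $F/F_i$ is Galois. He notes that no algorithm for common composites is apparent, the main obstacle being the lack of a degree bound.
* Piene and Shapiro [PS] gave an effective test for orbits of size at most a prescribed number.

No bound can depend on the degrees alone. If $\zeta$ is a primitive $m$-th root of unity, then $\mathbb C(z+1/z)\cap\mathbb C(z+\zeta/z)$ has index $2m$ in $\mathbb C(z)$; see [P2]. We prove that such examples and their elliptic analogues are the only source of unboundedness.

### 1.2 Results

Throughout, $K$ has characteristic zero, $F/K$ is finitely generated of transcendence degree one, and $X$ is its smooth projective model. We call $F$ *regular* if $K$ is algebraically closed in $F$.

A *correspondence* is a nonempty reduced curve $Y\subset X\times_K X$, invariant under exchanging the factors, with no component that is the diagonal or is contracted by a projection. Its *valency* $\Delta$ is the degree of either projection $p_1,p_2:Y\to X$. Its field of invariants is
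$$E=\{u\in F:\ u\circ p_1=u\circ p_2\text{ on }Y\}.$$
The symmetry requirement is harmless, since adding the transpose of a curve does not change $E$.

Let $F_1,\dots,F_r$ be subfields containing $K$, of finite indices $d_i$ not all equal to $1$, with models $X_i$. The non-diagonal components of the curves $X\times_{X_i}X$ form a correspondence with
$$E=F_1\cap\dots\cap F_r,\qquad \Delta\le\sum_i(d_i-1).\tag{1}$$

**Theorem A (structure).** *Let $F$ be regular of genus $g$, and let $Y$ be a correspondence of valency $\Delta$ with $E\ne K$. There is a field $E\subseteq F'\subseteq F$ with*
$$[F:F']\le 10^{13}(g+\Delta)^{13}$$
*such that either $F'=E$, or the Galois closure of $F'\bar K/E\bar K$ has genus at most one.*

Say that $K$ has *degree at most $D$* if it is an extension of degree at most $D$ of a purely transcendental field $\mathbb Q(t_1,\dots,t_m)$, with $m\ge0$. Every finitely generated $K$ has this property for some $D$.

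**Theorem B (uniform boundedness).** *There are computable functions $B$ and $c$, with $c(1)\le10^{15}$, such that the following holds whenever $K$ has degree at most $D$ and $F$ is regular of genus $g$.*

1. *For a correspondence of valency $\Delta$, either $E=K$ or $[F:E]\le B(g,\Delta,D)$.*
2. *For subfields $F_1,F_2\supset K$ of finite indices $d_1,d_2$, either $F_1\cap F_2=K$ or*
$$[F:F_1\cap F_2]\le c(D)\,(g+d_1+d_2)^{19}.$$

**Theorem C (decidability).** *There is an algorithm which takes a finitely generated field $K$, an extension $F/K$ as above (not necessarily regular), and a correspondence, and returns generators of $E$. In particular, it computes the intersection of any finitely many subfields of finite index containing $K$.*

Thus both questions of §1.1 are decidable. For example, if $f_1,f_2\in\mathbb Q(z)$ have a common composite over $\mathbb C$, they have one of degree at most $10^{15}(\deg f_1+\deg f_2)^{19}$. Section 6 gives a consequence for lattice walks.

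We have not optimized the constants. We make no claim in positive characteristic or in higher transcendence degree.

### 1.3 Method

We start from the idea that Bonnet and Hardouin [BH] used for quadrant walks with large steps: the orbit is a graph on which a Galois group acts transitively, and the fixed field of this group is the field of invariants. Related constructions appear in [Fr, Kr].

Our main observation is that, in this vertex-transitive graph, small powers of inertia generators have fixed sets with small boundary. A theorem of DeVos and Mohar then shows that these sets are almost empty or almost everything, unless the graph resembles a cycle. We remove the exceptional vertices by passing to a quotient with small blocks, and apply the Riemann–Hurwitz formula. Deducing a Galois closure of low genus from nearly uniform ramification has precedents in [P1, NZ].

## 2. The orbit graph

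Let $\Omega$ be an algebraic closure of $F$, and let $\iota:F\to\Omega$ be the inclusion. View the $K$-embeddings $F\to\Omega$ as points of $X(\Omega)$, and join $v$ to $w$ when $(v,w)\in Y(\Omega)$. This defines a $\Delta$-regular simple graph. In the situation (1), two distinct embeddings are adjacent when they agree on some $F_i$.

The group $\operatorname{Aut}(\Omega/K)$ acts by graph automorphisms. It acts transitively, because every embedding extends to an automorphism of $\Omega$. The *orbit graph* $\Gamma$ is the connected component of $\iota$, and $V$ is its vertex set. Hence $\Gamma$ is vertex-transitive. For regular $F$, it is unchanged by extension of constants.

The next lemma is essentially in [Fr, BH].

**Lemma 1.** *The set $V$ is finite if and only if $E$ is transcendental over $K$. In that case $V=\operatorname{Hom}_E(F,\Omega)$ and $|V|=[F:E]$. Moreover, if $F=K(u_1,\dots,u_m)$, then $E$ is generated over $K$ by the coefficients of*
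$$\prod_{v\in V}\Big(Z_0-\sum_{j=1}^m Z_j\,v(u_j)\Big).\tag{2}$$

*Proof.* Adjacent embeddings agree on $E$, so $V\subseteq\operatorname{Hom}_E(F,\Omega)$. If $E$ is transcendental, this gives $|V|\le[F:E]<\infty$.

Conversely, suppose $V$ is finite. Its stabilizer in $\operatorname{Aut}(\Omega/K)$ fixes the coefficients of (2). This stabilizer contains $\operatorname{Gal}(\Omega/F)$ and is transitive on $V$. So each coefficient $u$ lies in $F$ and satisfies $v(u)=u$ for all $v\in V$. Every component of $Y$ has a generic point of the form $(\iota,v)$, so $u\in E$.

Let $E_0\subseteq E$ be generated over $K$ by these coefficients. Every $\mathbb Q$-linear combination of the $u_j$ has degree at most $|V|$ over $E_0$. The primitive element theorem gives $[F:E_0]\le|V|$. Therefore $E$ is transcendental, and
$$|V|\le[F:E]\le[F:E_0]\le|V|.\qquad\square$$

For $A\subseteq V$, let $\delta(A)$ be the number of edges between $A$ and its complement. Let $\partial A$ be the set of vertices outside $A$ that have a neighbour in $A$.

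For the rest of this section, assume that $F$ is regular of genus $g$ and that $E\ne K$. Let $h:X\to C$ be the map of curves given by $E\subseteq F$. By regularity, $\Pi=\operatorname{Gal}(\Omega/E\bar K)$ is transitive on $V$.

For each $c\in C(\bar K)$, let $\gamma_c\in\operatorname{Aut}(\Gamma)$ generate the image of an inertia subgroup of $\Pi$ at $c$. The cycles of $\gamma_c$ on $V$ correspond to the points of $h^{-1}(c)$, and their lengths are the ramification indices. Put
$$\mu=2\Delta(g+\Delta).$$

**Lemma 2.** *There are integers $R_c\ge0$ with $\sum_cR_c\le\mu$ such that*
$$\delta(\operatorname{Fix}\gamma_c^m)\le 2mR_c\qquad\text{for all }m\ge1.$$

*Proof.* Let $\pi:\tilde Y\to X_{\bar K}$ be the first projection from the normalization of $Y_{\bar K}$. Write $e_y$ for its ramification index at $y$, and set
$$R_c=\sum_{h(\pi(y))=c}(e_y-1).$$

Consider a component of $\tilde Y$ whose two projections have degrees $a$ and $b$. By Castelnuovo's inequality [St, Theorem 3.11.3], its genus is at most $(a+b)g+(a-1)(b-1)$. By Riemann–Hurwitz, it contributes at most $2b(g+a-1)$ to $\sum_c R_c$. We have $a\le\Delta$, and the numbers $b$ add up to $\Delta$. So $\sum_c R_c\le\mu$.

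The directed edges of $\Gamma$ form the geometric generic fibre of $h\circ\pi$. Thus the cycles of $\gamma_c$ on directed edges correspond to the points $y$ above $c$. If $(v,w)$ lies in the cycle of $y$, and the cycle of $v$ has length $\ell$, then the cycle of $(v,w)$ has length $\ell e_y$.

Suppose $\gamma_c^m$ fixes $v$ but not $w$. Then $\ell\mid m$ and $\ell e_y\nmid m$. Hence $e_y\ge2$ and $\ell e_y\le 2m(e_y-1)$. Summing over $y$ proves the bound. $\square$

## 3. Two lemmas on vertex-transitive graphs

In this section $\Gamma$ is any finite connected vertex-transitive graph, with $n$ vertices and valency $\Delta\ge1$.

A *ring* is an $\operatorname{Aut}(\Gamma)$-invariant partition of the vertices, together with an $\operatorname{Aut}(\Gamma)$-invariant cycle graph whose vertices are the blocks. We use the following part of the main theorem of [DM].

**Theorem (DeVos–Mohar).** *Let $A$ be a nonempty set of vertices with $|A|\le n/2$, such that $A\cup\partial A$ induces a connected subgraph. Put $k=|\partial A|$, and suppose $\operatorname{diam}\Gamma\ge31(k+1)^2$. Then either $|A|\le2k^3+k^2$, or $\Gamma$ has a ring with blocks of size at most $k/2$.*

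Put $\phi(k)=31k(k+1)^2$. For $k,k'\ge0$ we have $\phi(k)+\phi(k')\le\phi(k+k')$.

**Lemma 3.** *Suppose $\Gamma$ has no ring with blocks of size at most $k_0/2$. If $|A|\le n/2$ and $\delta(A)\le k_0$, then $|A|\le\phi(\delta(A))$.*

*Proof.* Both $|A|$ and $\delta(A)$ are additive over the connected components of $A$. So we may assume that $A$ is nonempty and connected. Put $k=|\partial A|\le\delta(A)$. If $\operatorname{diam}\Gamma\ge31(k+1)^2$, the theorem gives $|A|\le\phi(k)$.

Otherwise we use the averaging argument of Babai and Szegedy [BS]. For each ordered pair of vertices, choose a shortest path uniformly at random. By transitivity, the expected number of these paths through any given vertex is at most $n(\operatorname{diam}\Gamma+1)$. At least $2|A|(n-|A|)\ge n|A|$ of the paths meet $\partial A$. Hence $|A|\le k(\operatorname{diam}\Gamma+1)\le\phi(k)$. $\square$

The next lemma is a quantitative relative of Trofimov's results on bounded automorphisms [Tr].

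**Lemma 4.** *Let $s\ge1$ be an integer. Let $N$ be the normal subgroup of $\operatorname{Aut}(\Gamma)$ generated by the automorphisms that move at most $s$ vertices. Then every $N$-orbit has at most $4\Delta s^2$ elements.*

*Proof.* Call these generators *small*, and let $O$ be an $N$-orbit. Define a graph $\Lambda$ on $O$ by joining $u$ to $\gamma u$ whenever $\gamma$ is small and $\gamma u\ne u$. This graph is connected. Conjugates of small elements are small, so $N$ acts on $\Lambda$ by automorphisms.

*Step 1: $\Lambda$ has diameter at most $s$.* Let a small $\gamma$ move $v\in O$. Consider the subgraph of $\Lambda$ induced on the vertices moved by $\gamma$, and let $S$ be the component containing $v$. Each $u\in S$ is adjacent to $\gamma u$, so $\gamma S=S$. Every neighbour of $S$ outside $S$ is fixed by $\gamma$. Hence the permutation $\gamma'$ that equals $\gamma$ on $S$ and the identity elsewhere is an automorphism of $\Lambda$.

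Since $S$ is connected and $|S|\le s$, the ball $B_\Lambda(v,s)$ contains $S$. Therefore
$$B_\Lambda(\gamma v,s)=\gamma' B_\Lambda(v,s)=B_\Lambda(v,s).$$
So adjacent vertices have the same ball of radius $s$. By connectedness all these balls coincide, and hence they equal $O$.

*Step 2: counting.* If $n<2s^2$, there is nothing to prove. Otherwise, choose the least radius for which the balls $B(u)$ of $\Gamma$ have size $b\ge2s^2$. By minimality,
$$b\le1+\Delta(2s^2-1)\le2\Delta s^2.$$

Fix $v\in O$. By Step 1, each $w\in O$ equals $\eta v$ for a product $\eta$ of at most $s$ small elements. This product moves at most $s^2$ vertices, and $B(w)=\eta B(v)$. Thus $|B(v)\cap B(w)|\ge b/2$. Double counting gives
$$|O|\,\frac b2\le\sum_{w\in \Gamma}|B(v)\cap B(w)|=\sum_{u\in B(v)}|B(u)|=b^2.$$
Hence $|O|\le2b\le4\Delta s^2$. $\square$

## 4. Proof of Theorem A

Let $n=|V|=[F:E]$ and $s=\phi(12\mu)$. Then $s\le10^5\mu^3$, so
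$$4\Delta s^2\le 4\cdot10^{10}\cdot 2^6\,\Delta^7(g+\Delta)^6\le10^{13}(g+\Delta)^{13}.$$
It therefore suffices to find $F'$ with $[F:F']\le4\Delta s^2$. If $n\le 4\Delta s^2$, take $F'=E$. From now on assume
$$n>4\Delta s^2.\tag{3}$$

Let $g_C$ be the genus of $C$. For positive integers $m_c$, almost all equal to $1$, put
$$\chi(m)=2g_C-2+\sum_c\Big(1-\frac1{m_c}\Big).$$
We use Hurwitz's classical observation that $\chi(m)>0$ implies $\chi(m)\ge1/42$.

Any $\operatorname{Aut}(\Gamma)$-invariant partition $\mathcal P$ of $V$ is invariant under $\operatorname{Gal}(\Omega/E)$. It therefore defines an intermediate field $F'$ such that $\mathcal P\cong\operatorname{Hom}_E(F',\Omega)$ and $[F:F']$ is the block size.

Let $o_c$ be the order of $\gamma_c$ on $\mathcal P$. The Galois closure of $F'\bar K/E\bar K$ has ramification index $o_c$ over $c$. By Riemann–Hurwitz, it has genus at most one exactly when $\chi(o)\le0$. So we need an invariant partition with $\chi(o)\le0$ and blocks of size at most $4\Delta s^2$.

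**Case 1: $\Gamma$ has a ring with blocks of size at most $6\mu$.** Let $\mathcal P$ be this ring, and let $n'$ be its number of blocks. Each $\gamma_c$ acts on $\mathcal P$ either as a rotation, with $n'/o_c$ cycles, or as a reflection, with $o_c=2$ and at most $n'/2+1$ cycles. The number $r$ of points $c$ giving reflections satisfies $r\le2\chi(o)+4$.

The genus of $F'$ is at most $g$, so Riemann–Hurwitz for $F'/E$ gives
$$2g-2\ge n'\chi(o)-r\ge(n'-2)\chi(o)-4.$$
If $\chi(o)>0$, then $n'\le2+42(2g+2)\le43\mu$. This gives $n\le258\mu^2$, contrary to (3). Hence $\chi(o)\le0$, as required.

**Case 2: there is no such ring.** Then Lemma 3 applies with $k_0=12\mu$. Define $m_c$ to be the least $m\in\{1,\dots,6\}$ with $|\operatorname{Fix}\gamma_c^m|>n/2$. Put $m_c=7$ if there is no such $m$. Away from the branch points of $h$, we have $m_c=1$.

For $m<m_c$, Lemmas 2 and 3 give $|\operatorname{Fix}\gamma_c^m|\le\phi(12R_c)$. So $\gamma_c$ has at most $6\phi(12R_c)$ cycles of length less than $m_c$. It has at most $n/m_c$ other cycles. Riemann–Hurwitz for $h$ now gives
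$$2g-2\ge n\chi(m)-6\sum_c\phi(12R_c)\ge n\chi(m)-6s.$$
If $\chi(m)>0$, then $n\le42(2g+6s)\le294s$, contrary to (3). Hence $\chi(m)\le0$.

Let $\mathcal P$ be the partition into orbits of the group $N$ of Lemma 4. It is invariant, and its blocks have size at most $4\Delta s^2$.

Suppose $m_c\le6$. The set of vertices moved by $\gamma_c^{m_c}$ has fewer than $n/2$ elements, and it has the same edge boundary as the fixed set. By Lemmas 2 and 3, it has at most $s$ elements. Thus $\gamma_c^{m_c}\in N$, and so
$$o_c\mid m_c\qquad\text{whenever }m_c\le6.\tag{4}$$

If no $m_c$ equals $7$, then (4) gives $\chi(o)\le\chi(m)\le0$.

If some $m_c$ equals $7$, then $\chi(m)\le0$ forces $g_C=0$. Since
$$\tfrac12+\tfrac23+\tfrac67>2\qquad\text{and}\qquad 3\cdot\tfrac12+\tfrac67>2,$$
the list of values $m_c>1$ either has at most two entries or is $(2,2,7)$. By (4), the list of values $o_c>1$ either has at most two entries or has the form $(2,2,e)$. In both cases $\chi(o)<0$. $\square$

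## 5. Proof of Theorem B

### 5.1 The arithmetic input

By Merel's theorem [Me], made effective by Parent [Pa], the order of the torsion group of an elliptic curve over a number field of degree at most $D$ is bounded by a computable function of $D$. For $D\le2$ this order is at most $24$ [KM, Ka].

**Lemma 5.** *There is a computable nondecreasing function $a(D)\ge60$, with $a(2)=144$, that has the following property. If $L$ has degree at most $D$, then every finite group of $L$-automorphisms of a regular function field of genus at most one over $L$ has order at most $a(D)$.*

*Proof.* In genus zero, the group has order at most $60$, or it is cyclic or dihedral. In the latter cases it contains an element whose order $m$ is at least half the order of the group. If $m>1$, the two fixed points of this element are defined over an extension of $L$ of degree at most two. Its derivative at either point is a primitive $m$-th root of unity. So $[\mathbb Q(e^{2\pi i/m}):\mathbb Q]\le2D$, which bounds $m$. For $D=2$ it gives $m\le12$.

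In genus one, a subgroup of index at most $6$ acts by translations. It embeds in $J(L)_{\rm tors}$, where $J$ is the Jacobian. Spread $J$ out to an elliptic scheme over a variety with function field $L$ that is finite étale, of degree at most $D$, over an open subset of an affine space over $\mathbb Q$. Specialize at a point lying above a rational point. In characteristic zero, specialization is injective on torsion. The bounds quoted above now apply. $\square$

### 5.2 The Galois closure

Take $F'$ from Theorem A. It remains to bound $[F':E]$. We may assume that the Galois closure $W\subset\Omega$ of $F'\bar K/E\bar K$ has genus at most one.

The field $W$ is generated by $\bar K$ and the conjugates of $F'$ over $E$, so it is Galois over $E$. Put $G=\operatorname{Gal}(W/E\bar K)$. Let $\mathcal H$ be the image of $\operatorname{Gal}(\Omega/F)$ in $\operatorname{Gal}(W/E)$. It is open, and by regularity it maps onto $\operatorname{Gal}(\bar K/K)$.

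The group $H=\mathcal H\cap G$ is the image of the stabilizer of $\iota$ in $\Pi$. It fixes $F'\bar K$. Hence it contains no nontrivial normal subgroup of $G$, and
$$[F':E]\le[G:H].\tag{5}$$

**Lemma 6.** *If an open subgroup $\mathcal H_0\le\mathcal H$ of index at most $q$ centralizes a subgroup $U\le G$, then $[U:U\cap H]\le a(qD)$.*

*Proof.* The fixed field $W_0$ of $\mathcal H_0$ is finite over $E$. Its constant field $K_0$ has degree at most $q$ over $K$. Its genus is at most one, because $W_0\bar K\subseteq W$. The group $U$ acts on $W_0$ by $K_0$-automorphisms, with kernel $U\cap\mathcal H_0\subseteq U\cap H$. Apply Lemma 5. $\square$

Let $\Sigma\subseteq G$ be the image of
$$\{\sigma\in\Pi:\ \sigma\iota\text{ is equal or adjacent to }\iota\}.$$
This set has the following properties.

* It generates $G$, because $\Gamma$ is connected and $\Pi$ is transitive on $V$.
* It is a union of at most $\Delta+1$ left cosets of $H$, and it is stable under conjugation by $\mathcal H$.
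* Each $\sigma\in\Sigma$ satisfies $[H:H\cap\sigma H\sigma^{-1}]\le\Delta$, because the stabilizer of $\iota$ permutes the neighbours of $\iota$.

The bounds on $[G:H]$ obtained below are all at least $60$, so we may assume $|G|>60$.

If $W$ has genus zero, then $G$ is cyclic or dihedral, and we let $T$ be its largest cyclic subgroup. If $W$ has genus one, we let $T$ be the subgroup of translations, which consists of the identity and the elements fixing no place. In both cases $T$ is abelian, is generated by two elements, and is normal in $\operatorname{Gal}(W/E)$. The quotient $G/T$ is cyclic of order $1,2,3,4$ or $6$. We write $T$ additively and put $T_0=T\cap H$.

**Lemma 7.** *We have $jT_0=0$ for some integer $1\le j\le\Delta$.*

*Proof.* If every element of $\Sigma$ acts on $T$ by $\pm1$, then $T_0$ is normal in $G$, and so $T_0=0$.

Otherwise $W$ has genus one, and some $\sigma\in\Sigma$ acts on $T$ through an automorphism $\zeta$ of the Jacobian of order $3$, $4$ or $6$. The subgroup $T_0\cap\zeta T_0=T_0\cap\sigma H\sigma^{-1}$ has some index $j\le\Delta$ in $T_0$. Thus $jT_0\subseteq\zeta T_0$, and therefore
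$$j(T_0+\zeta^{-1}T_0)\subseteq T_0.$$
The left side is stable under the ring $\mathbb Z+\mathbb Z\zeta^{-1}$, which contains all automorphisms of the Jacobian. It is therefore a normal subgroup of $G$ contained in $H$, so it is zero. $\square$

### 5.3 Proof of part 1

Lemma 7 gives $|H|\le6\Delta^2$, and hence $|\Sigma|\le12\Delta^3$. So the centralizer of $\Sigma$ in $\mathcal H$ is open of index at most $(12\Delta^3)!$. It centralizes $G$. By (5) and Lemma 6 with $U=G$, we may take
$$B(g,\Delta,D)=10^{13}(g+\Delta)^{13}\,a\big((12\Delta^3)!\,D\big).$$
This function is nondecreasing in each variable.

### 5.4 Proof of part 2

The case $d_1=d_2=1$ is trivial. Otherwise use the correspondence (1), and put $w=g+d_1+d_2$.

Let $G_i$ be the image of $\operatorname{Gal}(\Omega/F_i\bar K)$ in $G$. Then $\Sigma=G_1\cup G_2$. Each $G_i$ is normalized by $\mathcal H$ and contains $H$ with index at most $d_i$.

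Put $T_i=T\cap G_i$, so that $[T_i:T_0]\le d_i$. With $j$ as in Lemma 7, the integer
$$M=j\,[T_1:T_0]\,[T_2:T_0]\le\Delta d_1d_2\le w^3/4$$
kills both $T_1$ and $T_2$. Thus both lie in the $M$-torsion subgroup $T[M]$, which is normal in $\operatorname{Gal}(W/E)$.

Let $\mathcal H_0$ be the kernel of the action of $\mathcal H$ on $G/T$. Its index is at most $|\operatorname{Aut}(G/T)|\le2$. For $\eta\in\mathcal H_0$ and $\sigma\in G_i$, we have
$$\eta\sigma\eta^{-1}\sigma^{-1}\in G_i\cap T\subseteq T[M].$$
Since $G_1$ and $G_2$ generate $G$, the group $\mathcal H_0$ acts trivially on $G/T[M]$. Multiplication by $M$ is an equivariant isomorphism $T/T[M]\to MT$. Hence $\mathcal H_0$ centralizes $U=MT$.

Because $T$ is generated by two elements, $[T:U]\le M^2$. Lemma 6 gives
$$[G:H]\le6\,[T:T_0]\le6\,[T:U]\,[U:U\cap H]\le6M^2a(2D)\le\tfrac38\,w^6a(2D).$$
Combining this with (5) and Theorem A proves part 2 with $c(D)=4\cdot10^{12}\,a(2D)$. In particular, $c(1)=5.76\cdot10^{14}$. $\square$

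## 6. The algorithm

We first remove the regularity hypothesis.

**Lemma 8.** *Let $K$ have degree at most $D$. Let $L$ be the algebraic closure of $K$ in $F$, put $q=[L:K]$, and let $g$ be the genus of $F/L$. If $V$ is finite, then*
$$|V|\le(\Delta+1)^{q-1}\,B\big(g,(\Delta+1)^{2q-1},qD\big).$$

*Proof.* Colour each $v\in V$ by its restriction to $L$. There are at most $q$ colours. Let $V^*$ be the set of vertices with the colour of $\iota$.

Since $F\otimes_L\bar K$ is a field, any two vertices of the same colour are conjugate under $\operatorname{Aut}(\Omega/\bar K)$. This group preserves colours, so such vertices have the same colours among their neighbours. Paths in the quotient graph on colours therefore lift, starting from any vertex of the initial colour. Hence every vertex is within distance $q-1$ of $V^*$, and $|V|\le(\Delta+1)^{q-1}|V^*|$. We may assume $|V^*|>1$.

Join two distinct $L$-embeddings $F\to\Omega$ when their distance in the original graph is at most $2q-1$. This relation is symmetric, locally finite and $\operatorname{Aut}(\Omega/L)$-invariant. So it comes from a correspondence on the regular field $F/L$, of valency at most $(\Delta+1)^{2q-1}$.

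Its orbit is all of $V^*$. Indeed, take a path in $\Gamma$ between two vertices of $V^*$, and replace each of its vertices by a nearest vertex of $V^*$. Consecutive replacements are at distance at most $2q-1$. Lemma 1 and Theorem B now bound $|V^*|$. $\square$

**Proof of Theorem C.** The field $K$ is given as a finite extension of some $\mathbb Q(t_1,\dots,t_m)$, which supplies $D$. The field $F$ is given as the fraction field of $K[x,y]/(p)$. The correspondence is given by equations, or by generators of the subfields in (1). Factorization and elimination are effective over these fields. So we can compute in $\Omega$, test equality of embeddings, and list the neighbours of an embedding.

We have $q\le\deg p$ and $g\le(\deg p)^2$. Lemma 8 therefore gives a computable number $N_0$ such that either $|V|\le N_0$ or $V$ is infinite. Run a breadth-first search from $\iota$, stopping when it finishes or has found more than $N_0$ vertices.

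* If the search finishes, return the coefficients of (2). They generate $E$ by Lemma 1.
* Otherwise $V$ is infinite, so $E\subseteq L$ by Lemma 1. Compute $L$ by factoring $p$ over $\bar K$. Then $E$ is the set of $u\in L$ with $v(u)=u$ for every neighbour $v$ of $\iota$, which is found by linear algebra over $K$. For regular $F$, the answer is simply $K$. $\square$

For common composites, take $F=K(z)$ and $F_i=K(f_i)$. For separation of variables, take the function field of $p=0$ with its subfields $K(x)$ and $K(y)$.

### Quadrant walks

For walks with large steps, only a semi-algorithm for finiteness of the orbit was known [BBM, BH].

**Corollary 9.** *Let $S(x,y)$ be a Laurent polynomial involving both variables, with exponents in $[-\ell,\ell]^2$ and coefficients in an explicitly given field $K_0$ of degree at most $D$. It is decidable whether the orbit of the walk with step polynomial $S$ is finite. If it is finite, its size is bounded by a computable function of $\ell$ and $D$.*

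*Proof.* Take $K=K_0(S)$, $F=K_0(x,y)$, $F_1=K(x)$ and $F_2=K(y)$. The map $v\mapsto(v(x),v(y))$ identifies $V$ with the orbit of the walk. The field $K$ has degree at most $D$, and $x,y$ satisfy an equation over $K$ of degree at most $2\ell$ in each variable. Apply Lemma 8 and the proof of Theorem C. $\square$

For $\ell=1$, a finite group of the walk has order at most $12$, whatever the weights [HS]. For $\ell=2$, the dependence on $D$ cannot be removed. Put $P=x+1/x$ and $Q=y+1/y$, and take
$$S=P^2+\lambda PQ+Q^2,\qquad \lambda=2\cos(\pi/m),\quad m\ge3.$$
The two kinds of adjacency either fix $(P,Q)$ or act by the reflections $(P,Q)\mapsto(P,-\lambda P-Q)$ and $(P,Q)\mapsto(-P-\lambda Q,Q)$. These reflections generate a dihedral group of order $2m$. Each value of $(P,Q)$ has four lifts in the orbit, so the orbit has $8m$ elements.
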